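# Discontinuity of straightening at individual parabolic maps, and McMullen's problems on Bers slices of Blaschke products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a polynomial-like map of degree $d\ge3$ whose critical points all lie in one invariant parabolic basin. Exclude countably many explicitly described hybrid classes. We prove that straightening is discontinuous at such a map along *every* holomorphic one-parameter unfolding of the parabolic point, unless the map is conformally conjugate to a polynomial of degree $d$. This answers a question of Inou on dynamically defined one-parameter families. The same argument solves McMullen's 1992 problem on the base point dependence of Bers boundaries of Blaschke products, pointwise and for every pair of base points. We also prove McMullen's accompanying conjecture that the reduced boundary does not depend on the base point.

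## 1. Introduction

### The problems

Let $\mathcal B_d$ be the set of Blaschke products of degree $d$ fixing $0$ and $1$. Any $A,B\in\mathcal B_d$ can be glued along the circle to give a rational map $f(A,B)$. Fixing $A$ gives the *Bers slice* $\mathcal B(A)$. The slice $\mathcal B(z^d)$ is the central hyperbolic component of polynomials. Any two slices are related by the isomorphism
$$F=F_{A,\tilde A}:\mathcal B(A)\to\mathcal B(\tilde A),\qquad f(A,B)\mapsto f(\tilde A,B).$$
Let $\partial(A)$ be the quotient of $\partial\mathcal B(A)$ by quasiconformal conjugacy. McMullen [Mc1] posed the following, leaving implicit some finite marking data that we fix in §4.

- **Problem.** Show that for $d>2$ and $A\ne z^d$, the map $F_{z^d,A}$ does not extend to a homeomorphism between the boundaries.
- **Conjecture.** The map $F_{z^d,A}$ extends to a homeomorphism from $\partial(z^d)$ to $\partial(A)$.

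The inverse $F_{A,z^d}$ is a straightening map in the sense of Douady and Hubbard. Inou [I1, §1] asked:

- **Question.** Can straightening maps be discontinuous on dynamically defined complex one-parameter spaces?

### Previous results

For Teichmüller spaces, the analogue of the Problem is due to Kerckhoff and Thurston [KT]. The analogue of the Conjecture is due to Ohshika [O].

Douady and Hubbard [DH] proved that straightening is continuous in degree two. They also constructed a cubic-like family for which it is not, using two critical points in a parabolic basin.

Inou [I1] proved discontinuity for all renormalization combinatorics not of disjoint type. His argument needs a two-dimensional bifurcation, which led to his Question. Inou and Mukherjee [IM] treated antiholomorphic and real families.

The closest work is an unpublished manuscript of A. Epstein, which I know only through the account in [I1]. By that account, Epstein proves that straightening maps are discontinuous on the boundary of the main hyperbolic component. He shows that continuity would force an analytic conjugacy, using parabolic implosion and the analytic dependence of Écalle–Voronin invariants. His argument may well yield the bare non-extension statement in McMullen's Problem. The contributions claimed here are the pointwise and one-parameter theorems below, and the proof of the Conjecture.

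### Results

Call a polynomial-like map *central* if all its critical points lie in the immediate basin of an attracting fixed point. Call it *central parabolic* if they all lie in a single immediate basin $P$ of a fixed point of multiplier $1$. We always place this parabolic point at $0$.

Let $\phi:P\to\mathbb C$ be an attracting Fatou coordinate. A central parabolic map is **non-resonant** if
$$\phi(c_1)-\phi(c_2)\notin\mathbb Q\quad\text{for some critical points }c_1,c_2 .$$
For $d\ge3$, central parabolic hybrid classes form a family of complex dimension $d-2$, and only countably many are resonant (Lemma 2.1). Write $\chi(f)$ for the affine conjugacy class of the straightening of $f$.

**Theorem 1.** *Let $(f_\tau)_{\tau\in\mathbb D}$ be an analytic family of polynomial-like maps of degree $d\ge 3$. Suppose that $f_0$ is non-resonant central parabolic, and that its parabolic point splits into two distinct fixed points for small $\tau\neq0$. The following are equivalent.*

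1. *The map $\tau\mapsto\chi(f_\tau)$, defined on the connectedness locus, is continuous at $0$.*
2. *$\chi(f_\tau)$ has only finitely many accumulation points as $\tau\to0$ through central parameters.*
3. *Near its filled Julia set, $f_0$ is conformally conjugate to a polynomial of degree $d$.*

**Theorem 2 (Inou's Question).** *For uncountably many $\mu$, the curve*
$$\mathrm{Per}_1(\mu)=\{q_{\mu,a}(z)=\mu z+az^2+z^3:\ a\in\mathbb C\}$$
*contains a disc on which an iterate $q_{\mu,a}^m$ restricts to an analytic family of cubic-like maps with discontinuous straightening map.*

For $f\in\partial\mathcal B(A)$, the *impression* $I_F(f)$ is the set of limits of sequences $F(f_n)$ with $f_n\in\mathcal B(A)$ and $f_n\to f$.

**Theorem 3 (McMullen's Problem).** *Let $d\ge3$ and $A\in\mathcal B_d$. Then $\partial\mathcal B(A)$ contains uncountably many central parabolic maps, all but countably many of them non-resonant. At every non-resonant one $f$, and for every $\tilde A\neq A$, the impression of $F_{A,\tilde A}$ contains infinitely many Möbius conjugacy classes. In particular, $F_{A,\tilde A}$ has no continuous extension to $f$.*

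For example, the single polynomial $z+z^2+z^3$ is a point of discontinuity of $F_{z^3,A}$ for every $A\ne z^3$.

**Theorem 4 (McMullen's Conjecture).** *For $d\geq2$ and all $A,\tilde A\in\mathcal B_d$, the map $F_{A,\tilde A}$ extends to a homeomorphism*
$$\mathcal B(A)\sqcup\partial(A)\to\mathcal B(\tilde A)\sqcup\partial(\tilde A)$$
*for the quotient topologies.*

We do not decide continuity at the countably many resonant classes.

### Method

We use impressions as in the boundary extension theorem of Cao, Wang and Yin [CWY] for the parametrization $\mathcal B_d\to\mathcal B(z^d)$, and our argument resembles theirs. They show that an impression is large by approaching one boundary point along a one-parameter family of sequences. They then read off a conformal invariant of the attracting basin that survives in the limit.

Their invariant is the hyperbolic distance between two marked points. Ours is the relative position of two critical orbits in a linearizing coordinate, as the multiplier tends to $1$ along a horocycle. The main new observation is Lemma 3.1: as the horocycle varies, this one invariant determines the whole horn map. The parabolic map therefore never has to be varied.

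Recovering dynamics from horn maps is an established theme; see [LM, IM, CL].

## 2. Parabolic maps

Write $K_f$ and $J_f$ for the filled Julia set and the Julia set. A *conjugacy* between polynomial-like maps $f,g$ is an orientation-preserving conjugating homeomorphism between neighbourhoods of $K_f$ and $K_g$ that takes $K_f$ onto $K_g$. It is *hybrid* if it is quasiconformal and $\bar\partial h=0$ almost everywhere on $K_f$. Convergence $f_n\to f$ means uniform convergence on a fixed neighbourhood of $K_f$.

We use the following compactness property of straightening ([DH, Ch. II, §7]; see also [I1, §3]).

**(DH)** Let $(f_\tau)$ be an analytic family with $K_{f_0}$ connected. For $\tau$ near $0$ in the connectedness locus, one can choose hybrid conjugacies $h_\tau$ from $f_\tau$ to monic polynomials $g_\tau$, defined on a fixed neighbourhood of $K_{f_0}$, as follows. Every sequence $\tau\to0$ has a subsequence along which $g_\tau$ converges to a polynomial $g$, and $h_\tau$ converges uniformly to a quasiconformal conjugacy from $f_0$ to $g$.

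### Fatou coordinates

Let $f$ be central parabolic. Its immediate basin $P$ is completely invariant and equals $\operatorname{int}K_f$. There is thus only one petal, so $f''(0)\ne0$. By straightening and [RY], $J_f=\partial P$ is a Jordan curve. Being central parabolic is invariant under conjugacy.

The attracting Fatou coordinate $\phi:P\to\mathbb C$ is surjective and satisfies $\phi\circ f=\phi+1$. Moreover,
$$\phi(z)=\phi(z')\iff f^m(z)=f^m(z')\text{ for some }m\ge0.\tag{1}$$

Let $h$ be a conjugacy from $f$ to $g$, and let $\tilde\phi$ be an attracting Fatou coordinate of $g$. By (1), there is an orientation-preserving homeomorphism $\alpha$ of $\mathbb C$ with
$$\tilde\phi\circ h=\alpha\circ\phi,\qquad \alpha(Z+1)=\alpha(Z)+1.\tag{2}$$
If $h$ is holomorphic on an open set $O\subset P$, then $\alpha$ is holomorphic on $\phi(O)$. If $h$ is holomorphic on all of $P$, then $\alpha$ is a translation. In particular, non-resonance is a hybrid invariant.

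**Lemma 2.1.** *The central parabolic polynomials $z+a_2z^2+\dots+z^d$ form a non-empty open subset of $\mathbb C^{d-2}$. Only countably many of them are resonant.*

*Proof.* A rescaling of the unicritical map $(1+z/d)^d-1$ is an example. Where $a_2\neq0$, attracting petals can be chosen locally uniformly and Fatou coordinates depend holomorphically on the map. A compact connected subset of $P$ that meets a petal and contains the critical points in its interior therefore stays in the immediate basin under perturbation. This proves openness.

Mark the critical points. It suffices to show that the holomorphic map $(\phi(c_j)-\phi(c_1))_j$ has discrete fibres. Otherwise some fibre contains a non-constant holomorphic disc of polynomials $p_\tau$. Normalize $\phi_\tau(c_1(\tau))=0$, so that every $\phi_\tau(c_j(\tau))$ is constant.

We use the standard pull-back of holomorphic motions (cf. [MS]). The maps $\phi_\tau^{-1}\circ\phi_0$ move a petal holomorphically. This motion follows each critical orbit from some iterate on. After passing to a smaller disc that avoids a discrete set of collisions, it extends to the finitely many remaining points of the critical orbits, with constant critical multiplicities. Re-centre the disc at $0$.

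The motion now lifts under all iterates to the whole parabolic basin. It is conformal there because it preserves Fatou coordinates. Böttcher coordinates give a conformal motion of the basin of infinity. By the $\lambda$-lemma we obtain quasiconformal conjugacies from $p_0$ to $p_\tau$ that are conformal off the Julia set.

The Julia set of a geometrically finite polynomial has zero area [Mc2], so these conjugacies are affine. They fix $0$ and are tangent to the identity at infinity. Hence $p_\tau=p_0$, a contradiction. ∎

**Example.** The map $f(z)=z+z^2+z^3$ has non-real critical points $c,\bar c$. Its immediate basin is symmetric about $\mathbb R$, so it contains both. Choose $\phi$ real on $(-1,0)$, which it maps diffeomorphically onto $\mathbb R$.

Pulling back by $f$ continues $\phi^{-1}$ from a right half-plane to larger half-planes until a critical point is reached. If $\phi(c)$ were real, this could happen only over a real point, where $\phi^{-1}$ takes values in $(-1,0)$. It would therefore never happen, and $\phi^{-1}$ would be a bounded entire function. Thus $\phi(c)-\phi(\bar c)\notin\mathbb R$, and $f$ is non-resonant.

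### Parabolic implosion

Put $\mathbf e(Z)=e^{2\pi iZ}$. Let $\psi$ be the inverse of a repelling Fatou coordinate, extended by $\psi(Z+1)=f(\psi(Z))$. For large $M$, it is univalent on $\{\operatorname{Re}Z<-M\}$, and it is defined on $\{\operatorname{Im}Z>M\}$ with values in $P$.

Given $\phi$, we normalize $\psi$ so that
$$E(Z):=\phi(\psi(Z))=Z+o(1)\qquad(\operatorname{Im}Z\to+\infty).$$
The *horn map* is the germ $H(w)=w+O(w^2)$ defined by $H\circ\mathbf e=\mathbf e\circ E$.

For $s>0$ put
$$\lambda_{n,s}=\exp\frac{2\pi i}{n-is}\in\mathbb D,\qquad t=\mathbf e(is)=e^{-2\pi s}.$$
We use the following form of the Douady–Lavaurs–Shishikura theory ([Do], [S1, §4 and Appendix], [S2]).

**Implosion theorem.** *The following holds for every sufficiently large $M$, independently of $s$. Let $f_n\to f$ with $f_n(0)=0$ and $f_n'(0)=\lambda_{n,s}$, where $n$ runs through an infinite set. Put*
$$P^s=\{z\in P:\operatorname{Im}\phi(z)>M-s\},\qquad S=\{-M-2<\operatorname{Re}Z<-M,\ \operatorname{Im}Z>M\}.$$

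**(I1)** *For each $j\in\mathbb Z$, we have $f_n^{\,n+j}\to\psi(\phi+is+j)$ locally uniformly on $P^s$.*

**(I2)** *For large $n$ there are holomorphic maps $\psi_n$ on $S$ (perturbed inverse Fatou coordinates) and $R_n$ near $\{|w|\le e^{-2\pi M}\}$ (return maps) such that:*

- *$\psi_n\to\psi$ locally uniformly, and $\psi_n(Z)\to0$ as $\operatorname{Im}Z\to+\infty$;*
- *$R_n(0)=0$, and $R_n\to tH$ uniformly;*
- *if $Z,Z'\in S$ and $R_n(\mathbf e(Z))=\mathbf e(Z')$, then $\psi_n(Z')$ lies on the forward $f_n$-orbit of $\psi_n(Z)$.*

Fix $M$ so large that also $|H(w)|\le2|w|$ for $|w|\le r:=e^{-2\pi M}$.

**Lemma 2.2.** *There is $s_0$, depending only on $f$, with the following property. Let $s\ge s_0$ and let $f_n$ be as above. Then each compact subset of $P^s$ lies in the attracting basin of $0$ for $f_n$ when $n$ is large. Moreover, $f_n$ is central for large $n$.*

*Proof.* If $t\le1/8$, then (I2) and the Schwarz lemma give $|R_n(w)|\le|w|/2$ on $|w|\le r$ for large $n$. By (I2), the orbit of each point of $\psi_n(S)$ accumulates at the attracting point $0$. So $\psi_n(S)$ lies in its basin.

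Each point of $P^s$ has a compact neighbourhood $V$ with $\phi(V)+is+j\subset S$ for some integer $j$. By (I1) and Hurwitz's theorem, $f_n^{\,n+j}(V)\subset\psi_n(S)$ for large $n$. This proves the first claim.

Choose a compact connected set $L\subset P$ whose interior contains all the critical points and a pair of points $z_0,f(z_0)$. For large $s$ we have $L\subset P^s$. Then, for large $n$, the set $L$ lies in one component of the basin of $0$ and contains all critical points of $f_n$. Since $f_n(L)$ meets $L$, this component is invariant. It is therefore the immediate basin. ∎

Call $\Lambda\subset\mathbb D$ **ample** if, for an unbounded set of $s$, it contains infinitely many of the points $\lambda_{n,s}$. If a finite union of sets is ample, then so is one of them.

## 3. Rigidity

**Lemma 3.1.** *Let $H,\tilde H$ be holomorphic germs of the form $w+O(w^2)$. Let $r>0$, and let $v_1,v_2\in\mathbb C^*$ with $v_1/v_2$ not a root of unity. Suppose that, for a sequence of positive numbers $t\to0$, there are univalent maps $u_t$ on $\{|w|<r\}$ that fix $0,tv_1,tv_2$ and satisfy*
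$$u_t\circ(tH)=(t\tilde H)\circ u_t\quad\text{near }0.$$
*Then $H=\tilde H$.*

*Proof.* Let $\kappa_t,\tilde\kappa_t$ be the Koenigs coordinates of $tH,t\tilde H$, with derivative $1$ at $0$. With $w_j=(tH)^j(w)$ we have
$$\kappa_t(w)=w\prod_{j\ge0}\frac{H(w_j)}{w_j}.$$
For small $t$, we have $|w_j|\le2^{-j}|w|$ on a disc independent of $t$. Hence the $\kappa_t$, and likewise the $\tilde\kappa_t$, are holomorphic and uniformly bounded on a fixed disc.

Uniqueness of Koenigs coordinates gives $\tilde\kappa_t\circ u_t=u_t'(0)\,\kappa_t$ near $0$. Let $C=\max|v_j|$. Since $u_t$ fixes $0$ and $tv_1$, Koebe's distortion theorem shows that it maps $\{|w|\le Ct\}$ into $\{|w|\le2Ct\}$ for small $t$. The identity therefore holds on $\{|w|\le Ct\}$. Evaluating it at $tv_1$ and $tv_2$ gives
$$\frac{\tilde\kappa_t(tv_1)}{\kappa_t(tv_1)}=\frac{\tilde\kappa_t(tv_2)}{\kappa_t(tv_2)}.\tag{3}$$

Suppose that $\tilde H(w)-H(w)=\gamma w^{k+1}+O(w^{k+2})$ with $\gamma\ne0$ and $k\ge1$. Write $H=\sum H_mw^m$ and $\kappa_t=\sum b_mw^m$. The equation $\kappa_t(tH)=t\kappa_t$ gives
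$$(1-t^{m-1})\,b_m=H_m+\big(\text{a universal polynomial in }t\text{ and the }H_j,b_j\text{ with }j<m\big).$$
The same recursion holds for $\tilde\kappa_t$. With Cauchy's estimates, we get uniformly in small $t$
$$\tilde\kappa_t(w)-\kappa_t(w)=\frac{\gamma}{1-t^k}\,w^{k+1}+O(w^{k+2}).$$
Consequently
$$\frac{\tilde\kappa_t(tv_j)}{\kappa_t(tv_j)}=1+\gamma v_j^k\,t^k+O(t^{k+1}).$$
By (3), $v_1^k=v_2^k$, a contradiction. ∎

**Proposition 3.2.** *Let $f$ be non-resonant central parabolic, let $g$ be polynomial-like, and let $\Lambda$ be ample. For $\lambda\in\Lambda$, let $h_\lambda$ be a hybrid conjugacy between central maps $f_\lambda$ and $g_\lambda$, defined on a fixed neighbourhood of $K_f$. Assume that:*

- *$f_\lambda(0)=h_\lambda(0)=0$ and $f_\lambda'(0)=\lambda$;*
- *$f_\lambda\to f$ and $g_\lambda\to g$ as $\lambda\to1$ in $\Lambda$;*
- *every sequence $\lambda\to1$ in $\Lambda$ has a subsequence along which $h_\lambda$ converges uniformly to a conjugacy from $f$ to $g$.*

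*Then one of these limit conjugacies agrees on $K_f$ with a conformal conjugacy from $f$ to $g$.*

*Proof.* The map $g$ is central parabolic, and $g_\lambda'(0)=\lambda$. Objects attached to $g$ carry a tilde.

**Step 1: limits.** For an unbounded set of $s$, choose a limit $h_s$ of $h_\lambda$ along a subsequence of $(\lambda_{n,s})_n$. By Lemma 2.2, $h_s$ is holomorphic on $P^s$.

The set of all limit conjugacies is compact, by a diagonal argument. So along a sequence $s\to\infty$ we have $h_s\to h$, where $h$ is again a limit conjugacy. We use only these values of $s$. The sets $P^s$ exhaust $P$, so $h$ is holomorphic on $P$.

By (2), we may normalize $\tilde\phi$ so that $\tilde\phi\circ h=\phi$. This determines $\tilde\psi,\tilde E,\tilde H$.

Choose critical points $c_1,c_2$ as in the definition of non-resonance and put $v_j=\mathbf e(\phi(c_j))$. Then $v_1/v_2$ is not a root of unity. The points $h_s(c_j)$ are critical points of $g$ converging to $h(c_j)$. Hence $h_s(c_j)=h(c_j)$ for large $s$.

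**Step 2: the horn maps agree.** Let $\alpha_s$ be induced by $h_s$ as in (2). It fixes $\phi(c_1)$ and $\phi(c_2)$, and it is holomorphic on $\{\operatorname{Im}Z>M-s\}$. It preserves orientation and commutes with $Z\mapsto Z+1$, so it preserves the upper end of $\mathbb C/\mathbb Z$. Thus the formula $a_s\circ\mathbf e=\mathbf e\circ\alpha_s$ defines a univalent map $a_s$ on $\{|w|<r/t\}$ fixing $0,v_1,v_2$.

Take $z\in P$ with $Z=\phi(z)$ of large imaginary part. For $\lambda=\lambda_{n,s}$ with $n$ large in the chosen subsequence, Lemma 2.2 gives $z\in K_{f_\lambda}$. Hence
$$h_\lambda(f_\lambda^n(z))=g_\lambda^n(h_\lambda(z)).$$
Applying (I1) to both sides gives
$$h_s\big(\psi(Z+is)\big)=\tilde\psi\big(\alpha_s(Z)+is\big).$$
Now apply $\mathbf e\circ\tilde\phi$. We obtain
$$a_s(H(tw))=\tilde H(t\,a_s(w))\quad\text{near }w=0 .$$
The maps $u_t(w)=t\,a_s(w/t)$ therefore satisfy the hypotheses of Lemma 3.1. So $H=\tilde H$, and $E=\tilde E$ on an upper half-plane.

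**Step 3: extension across one point of $J_f$.** On that half-plane, $\tilde\phi\circ h\circ\psi=\tilde\phi\circ\tilde\psi$. By (1), for each $Z$ there is an integer $m\geq 0$ with $h(\psi(Z+m))=\tilde\psi(Z+m)$. The holomorphic functions $h\circ\psi$ and $\tilde\psi$ thus agree on an uncountable set, hence on the whole half-plane.

Let $\Pi$ be a left half-plane on which $\psi$ and $\tilde\psi$ are both univalent. Let $D$ be the component of $\Pi\cap\psi^{-1}(P)$ that contains the points of $\Pi$ of large imaginary part. Then $h\circ\psi=\tilde\psi$ on $D$.

We have $D\ne\Pi$, since otherwise the functional equation would extend $\psi$ to a bounded entire function. Choose $Z_0\in\Pi\cap\partial D$, so that $x_0=\psi(Z_0)\in J_f$. Since $J_f$ is a Jordan curve, $x_0$ has a neighbourhood $O\subset\psi(\Pi)$ with $O\cap P$ connected. Then $(\psi|_\Pi)^{-1}(O\cap P)\subset D$. So the conformal map $\eta=\tilde\psi\circ(\psi|_\Pi)^{-1}$ agrees with $h$ on $O\cap P$, and by continuity on $O\cap K_f$.

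**Step 4: extension across $J_f$.** Every $x\in J_f$ has an iterated preimage in $O$, and neither Julia set contains a critical point. For a suitable inverse branch, the map $\eta_x=g^m\circ\eta\circ f^{-m}$ is conformal near $x$ and agrees there with $h$ on $K_f$.

By compactness, such extensions exist on discs $\mathbb D(x,3\delta)$ with $\delta$ independent of $x\in J_f$. If $\mathbb D(x,\delta)$ meets $\mathbb D(y,\delta)$, then the convex set $\mathbb D(x,3\delta)\cap\mathbb D(y,3\delta)$ meets $P$, so the two extensions agree on it.

Thus $h|_{K_f}$ extends holomorphically to a neighbourhood of $K_f$. The extension is locally injective, and injective on $K_f$, so it is injective near $K_f$. It conjugates $f$ to $g$ by the identity theorem. ∎

## 4. Bers slices

Let $\Delta=\widehat{\mathbb C}\setminus\overline{\mathbb D}$. For $A\in\mathcal B_d$, let $\mathcal C(A)$ be the set of rational maps $f$ of degree $d$ with $f(0)=0$ for which there is a univalent map
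$$\rho_f:\Delta\to\widehat{\mathbb C}\setminus\{0\},\qquad\rho_f(z)=z+O(1)\text{ at }\infty,\qquad f\circ\rho_f=\rho_f\circ A .$$
The image $\Omega_f$ of $\rho_f$ is completely invariant, so it is the basin of infinity. Hence $\rho_f$ is unique.

Choose $R>1$ so that $Y_0=\{|z|>R\}\cup\{\infty\}$ contains all critical points and poles of $A$ in $\Delta$. The sets $Y_j=A^{-j}(Y_0)$ are nested Jordan domains exhausting $\Delta$. Each $f\in\mathcal C(A)$ is polynomial-like of degree $d$ on the complement of $\rho_f(\overline{Y_1})$, with connected filled Julia set $K_f=\widehat{\mathbb C}\setminus\Omega_f$.

The mating $f(A,B)$ is the map $f\in\mathcal C(A)$ with the following properties. Its Julia set is a quasicircle, and there is a conformal conjugacy $\iota:\mathbb D\to\operatorname{int}K_f$ from $B$ to $f$ with $\iota(0)=0$ and $\iota(1)=\rho_f(1)$.

A hyperbolic map with exactly two Fatou components has a quasicircle as its Julia set [CG, Ch. VI]. So $\mathcal B(A)$ consists exactly of the central maps in $\mathcal C(A)$ with attracting point $0$. It is open in $\mathcal C(A)$.

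A quasiconformal conjugacy $h$ of the sphere between $f_1,f_2\in\mathcal C(A)$ is *marked* if it fixes $0$ and $\infty$, and $\rho_{f_2}^{-1}h\rho_{f_1}$ fixes the boundary point $1$. The reduced boundary $\partial(A)$ is the quotient of $\partial\mathcal B(A)=\overline{\mathcal B(A)}\setminus\mathcal B(A)$ by marked quasiconformal conjugacy.

### Comparison maps

For each $A$, fix a quasiconformal self-map $Q_A$ of $\overline\Delta$ that fixes $1$ and $\infty$ and conjugates $z^d$ to $A$ near the circle. It is obtained in the usual way [DH]: match fundamental annuli by a diffeomorphism, lift under the dynamics, and precompose with a rotation commuting with $z^d$.

Put $Q_{A,\tilde A}=Q_{\tilde A}\circ Q_A^{-1}$. Its boundary value $k_{A,\tilde A}$ is the unique orientation-preserving circle conjugacy from $A$ to $\tilde A$ fixing $1$.

A **comparison map** from $f\in\mathcal C(A)$ to $g\in\mathcal C(\tilde A)$ is a quasiconformal homeomorphism $h$ of the sphere such that
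$$h(0)=0,\qquad h\circ\rho_f=\rho_g\circ Q_{A,\tilde A},\qquad h\circ f=g\circ h\ \text{ on }K_f .$$
It is then a conjugacy near $K_f$. Inverses and compositions of comparison maps are comparison maps.

**Lemma 4.1.**

1. *For each $f\in\mathcal C(A)$ there is a unique $g\in\mathcal C(\tilde A)$ admitting a hybrid comparison map from $f$. The resulting bijection $F:\mathcal C(A)\to\mathcal C(\tilde A)$ sends $f(A,B)$ to $f(\tilde A,B)$.*
2. *$\mathcal C(A)$ is compact. If $f_n\to f$ and $F(f_n)\to g$, then a subsequence of the hybrid comparison maps converges uniformly to a comparison map from $f$ to $g$.*
3. *$F:\mathcal B(A)\to\mathcal B(\tilde A)$ is a homeomorphism.*

*Proof.* Write $Q=Q_{A,\tilde A}$.

(1) On $\Omega_f$, replace $f$ by $\rho_fQ^{-1}\tilde AQ\rho_f^{-1}$. This changes nothing near $K_f$. The new quasiregular map preserves the Beltrami coefficient that equals that of $Q\rho_f^{-1}$ on $\Omega_f$ and vanishes on $K_f$. Integrate it by a map $h$ fixing $0$ and $\infty$, scaled so that $h\rho_fQ^{-1}(z)=z+O(1)$. This produces $g$.

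A hybrid comparison map between two elements of $\mathcal C(\tilde A)$ is conformal on the sphere. By the normalizations it is the identity. This gives uniqueness and bijectivity. If $f=f(A,B)$, then $h\circ\iota$ exhibits $g$ as $f(\tilde A,B)$.

(2) Let $f_n\in\mathcal C(A)$. After passing to a subsequence, $\rho_{f_n}$ converges to a normalized univalent map $\rho$ omitting $0$. Also $f_n$ converges, off a finite set, to a rational map $f$ of degree at most $d$. The equation $f\rho=\rho A$ forces $\deg f=d$. So the convergence is uniform on the sphere, and $f\in\mathcal C(A)$.

The hybrid comparison maps have dilatation at most that of $Q$. They converge on $\Omega_f$ to $\rho_gQ\rho_f^{-1}$. Hence a subsequence converges uniformly to a quasiconformal homeomorphism. The conjugacy equations hold off $\rho_{f_n}(\{|z|\ge R'\})$ for a fixed $R'>1$, so they pass to the limit on $K_f$.

(3) If $f\in\mathcal B(A)$ in (2), then compact subsets of the basin of $0$ persist under perturbation. The limit map is therefore conformal on $\operatorname{int}K_f$. Since $J_f$ has zero area, it is hybrid, and $g=F(f)$. The same argument applies to $F^{-1}$. ∎

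### Perturbing inside a slice

**Lemma 4.2.** *Let $f\in\mathcal C(A)$. Let $G$ be holomorphic and sufficiently close to $f$ on a fixed neighbourhood of $K_f$, with $G(0)=0$ and $K_G$ connected. Then there is a hybrid conjugacy fixing $0$ from $G$ to some $f_G\in\mathcal C(A)$. Moreover, $f_G\to f$ as $G\to f$.*

*Proof.* Let $W=\rho_f(Y_1)$. Choose a smooth cutoff function $\beta$ equal to $1$ on a neighbourhood $V$ of $K_f$, supported in the domain of $G$ and off $\overline W$. Put $\widehat G=f+\beta\,(G-f)$.

The map $f$ has no critical points on the support of $d\beta$. So $\widehat G$ is quasiregular of degree $d$, with dilatation tending to $1$ as $G\to f$.

We have $\widehat G=f$ on the forward invariant set $W$. There is also an $m$, independent of $G$, such that $\widehat G^m$ maps the complement of $V$ into $W$. Thus each orbit meets the support of $d\beta$ at most $m$ times, and the points that never enter $W$ are those of $K_G$.

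Pull back the standard conformal structure from $W$, and keep the standard structure on $K_G$. The resulting invariant Beltrami coefficient tends to $0$ in $L^\infty$. Integrate it by $\xi$, with $\xi(0)=0$ and $\xi(z)=z+O(1)$ at infinity. Then $\xi\to\mathrm{id}$, and the rational map $f_G=\xi\widehat G\xi^{-1}$ tends to $f$.

It remains to show that $f_G\in\mathcal C(A)$. The map $\rho=\xi\circ\rho_f$ is a conformal conjugacy from $A$ to $f_G$ on $Y_1$. Put $W_j=f_G^{-j}(\rho(Y_0))$. Counting degrees gives $\rho(Y_1)=W_1$.

Each $W_j$ is connected, because $W_0$ contains all poles. Each contains exactly $d-1$ critical points, all in $W_0$, because the other $d-1$ lie in $\xi(K_G)$. By the Riemann–Hurwitz formula, each $W_j$ is a disc.

Suppose that $\rho$ has been extended to a conformal conjugacy $Y_j\to W_j$, where $j\ge1$. The coverings $\rho A:Y_{j+1}\to W_j$ and $f_G:W_{j+1}\to W_j$ are unbranched off a finite set $X\subset W_0$. The map $\rho$ identifies them over $W_{j-1}$. Since $W_{j-1}\setminus X\hookrightarrow W_j\setminus X$ is a homotopy equivalence, this identification extends over $W_j$. By induction $\rho$ extends to $\Delta$, as required. ∎

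The last lemma is a special case of a theorem of Shub and Sullivan [SS].

**Lemma 4.3.** *If $k=k_{A,\tilde A}$ extends conformally to a neighbourhood of the circle, then $A=\tilde A$.*

*Proof.* The extension maps some annulus $\{r_0<|z|<1\}$ into $\mathbb D$. Given $\varepsilon>0$, choose $N$ so that $A^N$ maps $\{|z|\le r_0\}$ into $\{|z|<\varepsilon\}$. The function
$$z\mapsto d^{-N}\sum_{A^N(y)=z}\tilde A^N(k(y)),$$
with preimages counted with multiplicity, is holomorphic and bounded by $1$ on $\{\varepsilon<|z|<1\}$. It equals $k$ near the circle.

So $k$ extends holomorphically to the punctured disc, and then to $\mathbb D$. It has degree one on the circle, so it is an automorphism of $\mathbb D$. It conjugates $A$ to $\tilde A$, so it fixes $0$. As it also fixes $1$, it is the identity. ∎

## 5. Proofs of the theorems

### Proof of Theorem 1

After the substitution $\tau\mapsto\tau^2$, the two fixed points near $0$ depend holomorphically on $\tau$. Translate one of them to $0$.

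The implication (1)⇒(2) is immediate. The implication (3)⇒(1) is Lemma 4.2 with $A=z^d$, applied after conjugating $f_0$ to a monic polynomial fixing $0$.

Assume (2). The multiplier $f_\tau'(0)$ equals $1$ at $\tau=0$ and differs from $1$ for small $\tau\ne0$. It is therefore an open map. For $\lambda\in\mathbb D$ near $1$, choose $\tau(\lambda)$ with multiplier $\lambda$, such that $\tau(\lambda)\to0$ as $\lambda\to1$. By Lemma 2.2, the set $\Lambda$ of $\lambda$ for which $f_{\tau(\lambda)}$ is central is ample.

Take $h_\lambda,g_\lambda$ from (DH), translated so that $h_\lambda(0)=0$. An affine conjugacy class contains only finitely many monic polynomials fixing $0$. So by (2), the polynomials $g_\lambda$ have finitely many accumulation points as $\lambda\to1$.

Partition $\Lambda$ according to the accumulation point nearest to $g_\lambda$. One part is ample, and $g_\lambda$ converges along it. Proposition 3.2 gives (3). ∎

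### Proof of Theorem 2

We use two published results.

- By Shen and Wang [SW], a primitive postcritically finite hyperbolic polynomial can be tuned with any polynomial of the matching type with connected Julia set. Apply this to a primitive $z^3+c$ whose critical point has period $m\ge2$. Then every cubic with connected Julia set is hybrid equivalent to a cubic-like restriction of $q^m$ for some cubic $q$.
- By Inou [I2], two polynomials with conformally conjugate polynomial-like restrictions have the same degree.

A cubic has only finitely many immediate parabolic basins. So by the first result and Lemma 2.1, there are uncountably many conjugacy classes of cubics $q$ for which $q^m$ has a non-resonant central parabolic cubic-like restriction. By the second result, no such restriction is conformally conjugate to a cubic, since $3^m\neq3$.

Let $\mathfrak D(\mu,a)$ be the discriminant of $q_{\mu,a}^m(z)-z$. It is a polynomial with $\mathfrak D(0,0)\neq0$. Hence the set $X=\{\mu:\mathfrak D(\mu,\cdot)\equiv0\}$ is finite.

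The three fixed point multipliers of $q_{\mu,a}$ have sum $6-3\mu+a^2$. Thus only finitely many conjugacy classes of cubics have all three multipliers in $X$. All but finitely many of our cubics are therefore conjugate to some $q_{\mu,a_0}$ with $\mu\notin X$.

For such a pair, $a_0$ is an isolated zero of $\mathfrak D(\mu,\cdot)$, so the parabolic point splits for nearby $a\neq a_0$. By Theorem 1, the straightening of the restrictions of $q_{\mu,a}^m$ is discontinuous at $a_0$. Each $\mu\notin X$ accounts for only finitely many $a_0$, so uncountably many $\mu$ occur. ∎

### Proof of Theorem 3

Apply Lemma 2.1 and the bijection $\mathcal C(z^d)\to\mathcal C(A)$ of Lemma 4.1(1). They show that $\mathcal C(A)$ contains uncountably many central parabolic maps, and that only countably many of these are resonant.

Let $f$ be one of these central parabolic maps. By Lemma 2.2, the polynomial-like map $\lambda f$ is central for an ample set $\Lambda$ of $\lambda$ near $1$. Lemma 4.2 gives maps $f_\lambda\in\mathcal B(A)$ with $f_\lambda'(0)=\lambda$ and $f_\lambda\to f$. Hence $f\in\partial\mathcal B(A)$.

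Now suppose that $f$ is non-resonant and that $I_F(f)$ meets only finitely many Möbius conjugacy classes. We show that $A=\tilde A$.

By Lemma 4.1(2), every $g\in I_F(f)$ is central parabolic. A Möbius conjugacy between two such maps fixes $0$ and $\infty$, so it has the form $z\mapsto\omega z$. In the coordinates $\rho_g$ it becomes the rotation by $\omega$ and commutes with $\tilde A$. Thus $\omega$ is a fixed point of $\tilde A$. Each conjugacy class therefore contributes finitely many maps, and $I_F(f)$ is finite.

As in the proof of Theorem 1, pass to an ample subset of $\Lambda$ along which $F(f_\lambda)$ converges to some $g$. By Lemma 4.1(2) and Proposition 3.2, some comparison map $h$ from $f$ to $g$ agrees on $K_f$ with a conformal conjugacy $\eta$.

Both Julia sets are Jordan curves, so $\rho_f$ and $\rho_g$ extend homeomorphically to the circle. The map $\rho_g^{-1}\eta\rho_f$ is conformal on an annulus just outside the circle. Its boundary value is $\rho_g^{-1}h\rho_f=k_{A,\tilde A}$. Schwarz reflection and Lemma 4.3 give $A=\tilde A$. ∎

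### Proof of Theorem 4

This proof uses only the compactness idea behind (DH). Write $f_1\sim f_2$ if $f_1=f_2$, or if $f_1,f_2\in\partial\mathcal B(A)$ are related by a marked quasiconformal conjugacy.

**Claim.** *For $f_1,f_2\in\partial\mathcal B(A)$, we have $f_1\sim f_2$ if and only if there is a comparison map from $f_1$ to $f_2$.*

Since $Q_{A,A}=\mathrm{id}$, a comparison map is a marked conjugacy on the whole sphere.

Conversely, let $h$ be a marked conjugacy. The quasiconformal map $\rho_{f_2}^{-1}h\rho_{f_1}$ commutes with $A$ and fixes $1$, so it is the identity on the circle. It therefore moves points of $\Delta$ a bounded hyperbolic distance.

Define $h^*=h$ on $K_{f_1}$ and $h^*=\rho_{f_2}\rho_{f_1}^{-1}$ on $\Omega_{f_1}$. The hyperbolic distance in $\Omega_{f_2}$ between $h^*(z)$ and $h(z)$ is bounded. Their Euclidean distance thus tends to $0$ as $z\to K_{f_1}$, so $h^*$ is a homeomorphism.

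By the Bers–Rickman lemma [DH, Ch. I, Lemma 2], a homeomorphism is quasiconformal if it is quasiconformal off a compact set and agrees on that set with a quasiconformal map. Hence $h^*$ is a comparison map. This proves the Claim.

Let $\Gamma\subset\overline{\mathcal B(A)}\times\overline{\mathcal B(\tilde A)}$ be the closure of the graph of $F|_{\mathcal B(A)}$. It is compact and projects onto both factors. By Lemma 4.1(2) and (3), each pair in $\Gamma$ either lies on the graph or consists of two boundary points joined by a comparison map.

Comparison maps can be composed and inverted. So the Claim gives
$$f_1\sim f_2\iff g_1\sim g_2\qquad\text{for all }(f_1,g_1),(f_2,g_2)\in\Gamma .$$
Thus $\Gamma$ induces a bijection $\widehat F$ of the quotient spaces. It extends $F$ and takes $\partial(A)$ onto $\partial(\tilde A)$.

Let $\pi,\tilde\pi$ be the quotient maps. For a closed set $C$ in the target,
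$$\pi^{-1}\big(\widehat F^{-1}(C)\big)=\mathrm{pr}_1\Big(\Gamma\cap\big(\overline{\mathcal B(A)}\times\tilde\pi^{-1}(C)\big)\Big).$$
This set is compact, hence closed in $\overline{\mathcal B(A)}$. So $\widehat F$ is continuous. By symmetry, so is its inverse. ∎
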